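\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{corr}{Corollary}[section]

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[Meromorphic functions and volume growth]{On meromorphic functions and volume growth of K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

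\begin{abstract}
We study meromorphic functions of finite degree on a complete K\"ahler manifold $M^n$ with nonnegative Ricci curvature. We show that they form the function field of a rationally connected projective manifold, and that $M$ has maximal volume growth if this manifold has dimension $n$. In particular, $n$ algebraically independent holomorphic functions of polynomial growth force maximal volume growth. If the Ricci curvature is positive at one point, then so does average quadratic decay of the scalar curvature. Together with a recent estimate of Jiang--Liu, this proves the analogue for Ricci curvature of a conjecture of Ni.
\end{abstract}

\section{Introduction}
The relation between volume growth, curvature decay and function theory is a central theme in the study of complete noncompact K\"ahler manifolds. For positive bisectional curvature, Yau (\cite{Y}) predicted that maximal volume growth forces the curvature to decay quadratically on average. Ni (\cite{Ni}) conjectured that, if the bisectional curvature is nonnegative and positive at one point, then three properties are equivalent: maximal volume growth, average quadratic decay of the scalar curvature, and the existence of a nonconstant holomorphic function of polynomial growth. This was settled by the work of Ni--Tam and Liu (\cite{NT1,NT2,L1,L2}). The proofs use the three circle theorem and the preservation of plurisubharmonicity by the heat flow, and neither is available under a Ricci bound alone.

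For nonnegative Ricci curvature, the structure theory of Mok, Liu, Jiang--Liu and Dai--Liu (\cite{Mo,L3,JL,DL}) takes maximal volume growth as a hypothesis. In particular, by \cite{JL} it implies average quadratic decay. To our knowledge it has remained open whether, conversely, average quadratic decay or a large supply of functions implies maximal volume growth.

Let $(M,\omega)$ be a connected complete noncompact K\"ahler manifold of complex dimension $n$ with $\ric\ge0$. Fix $p\in M$, and write $B_r=B(p,r)$, $V(r)=\Vol(B_r)$ and
$$\theta(M)=\lim_{r\to\infty}r^{-2n}V(r).$$
Maximal volume growth means $\theta(M)>0$. For a positive Radon measure $\mu$ we put
\begin{equation}\label{eqn:D}
D(\mu)=\limsup_{R\to\infty}\frac1{\log R}\int_1^R\frac{r^2\mu(B_r)}{V(r)}\,\frac{dr}{r},
\end{equation}
and we identify a function $e\ge 0$ with the measure $e\,dV$. Thus $D(e)<\infty$ is a weak form of average quadratic decay. A meromorphic function $f$ has \emph{finite degree} if
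$$D\Big(\frac{|\partial f|^2}{(1+|f|^2)^2}\Big)<\infty.$$
Let $\cK(M)$ be the set of such functions. On $\mathbb C^n$ they are the rational functions. Our first result is the following.

\begin{theorem}\label{thm:1}
Let $M^n$ be a complete noncompact K\"ahler manifold with $\ric\ge0$.
\begin{enumerate}[label=(\arabic*)]
\item $\cK(M)$ is a finitely generated field over $\mathbb C$, of transcendence degree $\kappa(M)\le n$.
\item $\cK(M)$ is the function field of a rationally connected projective manifold.
\item If $\kappa(M)=n$, then $M$ has maximal volume growth.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (2) is modelled on theorems of Noguchi--Winkelmann and Campana--Winkelmann (\cite{NW,CW}) on nondegenerate meromorphic maps of small order from $\mathbb C^n$. For holomorphic functions of polynomial growth, dimension estimates and the resulting bounds on the transcendence degree can be found in \cite{Ni,Wa}.
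\end{remark}

Holomorphic functions of polynomial growth have finite degree. Hence we obtain the following statement, which for nonnegative bisectional curvature goes back to Liu (\cite{L1}).

\begin{corr}\label{cor:1}
If $M$ is as in Theorem \ref{thm:1} and carries $n$ algebraically independent holomorphic functions of polynomial growth, then $M$ has maximal volume growth.
\end{corr}

We now turn to the scalar curvature $S=\tr_\omega\ric$.

\begin{theorem}\label{thm:2}
Let $M^n$ be a complete noncompact K\"ahler manifold with $\ric\ge0$. If $D(S)<\infty$, then
\begin{equation}\label{eqn:ricn}
\int_M\ric^n\le C(n)\,\theta(M)\,D(S)^n.
\end{equation}
If $\ric>0$ at one point, then the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $M$ has maximal volume growth;
\item $\displaystyle\sup_{r>0}\frac{r^2}{V(r)}\int_{B_r}S\,dV<\infty$;
\item $D(S)<\infty$;
\item $\kappa(M)=n$.
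\end{enumerate}
\end{theorem}

\begin{remark}
The implication (a)$\Rightarrow$(b) is the theorem of Jiang--Liu, and we only quote it. Positivity at one point cannot be dropped, as a flat cylinder shows. Nor can (d) be replaced by the existence of one nonconstant holomorphic function of polynomial growth, as in Ni's formulation. A counterexample is the product of the cigar with a positively curved plane of quadratic area growth. We do not determine the best constant in \eqref{eqn:ricn}.
\end{remark}

Mok (\cite{Mo}) proved that $M$ is quasi-projective if $\ric>0$, the volume growth is maximal, $S$ decays quadratically and $\int_M\ric^n<\infty$. Dai--Liu (\cite{DL}) removed the last two hypotheses. Combining their theorem with Theorem \ref{thm:2}, one can instead keep only an averaged form of the decay hypothesis.

\begin{corr}\label{cor:2}
A complete noncompact K\"ahler manifold with $\ric>0$ and $D(S)<\infty$ is biholomorphic to a quasi-projective variety.
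\end{corr}

The proofs rest on two dimension counts. The first, in Section 3, bounds the average vanishing order of a linear system at a general point. It uses generalized Wronskians (cf.\ \cite{Fu}) and a heat kernel characteristic function (cf.\ \cite{At,Do}), followed by Siegel's classical argument (\cite{Si}). The second, in Section 4, bounds the number of sections of a semipositive line bundle in terms of $\theta(M)$. As in \cite{Mo,DL}, we change the hermitian metric by solving a scalar equation, so that only the trace of its curvature is controlled. We then select a scale by the determinant argument of Colding--Minicozzi and Li (\cite{CM,Li}). At that scale we estimate the Bergman function, as in the local holomorphic Morse inequalities (\cite{Be}).

Below, $C$ and $c$ are positive constants whose values may change. We write $dV=\omega^n/n!$, $\tr=\tr_\omega$ and $\Delta=\tr\ddbar$, which is half the Laplace--Beltrami operator. The distance to $p$ is $r$, and $\Omega$ is the holomorphic cotangent bundle of $M$.

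\section{Preliminaries}
In this section we collect the known results that we need, and prove an inequality of Jensen type. The manifold $M$ is always as in Theorem \ref{thm:1}.

Let $H(x,y,s)$ be the heat kernel of $\partial_s-\Delta$, and let $P_s\mu(x)=\int H(x,y,s)\,d\mu(y)$. By Li--Yau (\cite{LY}), $H(x,\cdot,s)$ has integral $1$ and
\begin{equation}\label{eqn:gauss}
\frac{c\,e^{-Cd(x,y)^2/s}}{\Vol B(x,\sqrt s)}\le H(x,y,s)\le\frac{C\,e^{-cd(x,y)^2/s}}{\Vol B(x,\sqrt s)},
\end{equation}
with constants depending only on $n$. Moreover, for $\mu\ge0$ and $0<s<s'$,
\begin{equation}\label{eqn:harnack}
P_s\mu(x)\le\Big(\frac{s'}{s}\Big)^n\exp\Big(\frac{d(x,y)^2}{2(s'-s)}\Big)P_{s'}\mu(y).
\end{equation}
If $f\ge0$ is Lipschitz and $\Delta f\ge-A\rho^{-2}f$ weakly on $B(x,\rho)$, then
\begin{equation}\label{eqn:mv}
f(x)\le\frac{C(n,A)}{\Vol B(x,\rho)}\int_{B(x,\rho)}f\,dV.
\end{equation}
This is the mean value inequality of Li--Schoen (\cite{LS}), applied to the subharmonic function $f(x)e^{\sqrt{2A}\,y/\rho}$ on $M\times\mathbb R$.

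\begin{theorem}[\cite{De}]\label{thm:L2}
Let $E$ be a hermitian holomorphic line bundle on a complete K\"ahler manifold, with smooth curvature $\Theta\ge0$. Let $\gamma$ be the smallest eigenvalue of $\Theta$. If $\tau$ is a smooth $\bar\partial$-closed $E$-valued $(n,1)$-form with compact support in $\{\gamma>0\}$, then $\tau=\bar\partial v$ for some $v$ with $\int|v|^2\le\int\gamma^{-1}|\tau|^2$.
\end{theorem}

\begin{theorem}[\cite{CDP}]\label{thm:CDP}
Let $Y$ be a projective manifold and $\cO(1)$ an ample line bundle. If there is $C>0$ such that $H^0(Y,\Omega_Y^{\otimes j}\otimes\cO(l))=0$ for all positive integers $j,l$ with $j\ge Cl$, then $Y$ is rationally connected.
\end{theorem}

\begin{theorem}[\cite{JL}]\label{thm:JL}
On a complete K\"ahler $n$-manifold with $\ric\ge0$ and $\Vol(B_1)\ge v>0$, one has $\int_{B_1}S\,dV\le C(n,v)$.
\end{theorem}

We write a hermitian metric on a line bundle $L$ as $e^{-\varphi}$, with curvature $\ddbar\varphi$. The local weights $\varphi$ are allowed to be differences of plurisubharmonic functions.

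\begin{lemma}\label{lem:bochner}
If $W$ is a nonzero holomorphic section of $\Omega^{\otimes j}\otimes L$, then $u=\log(|W|^2e^{-\varphi})$ is locally integrable and $\Delta u\ge-\Delta\varphi$ in the sense of distributions.
\end{lemma}
\begin{proof}
In a local frame of $L$, the section $W$ is a holomorphic covariant tensor. Since $\ric\ge0$, the Bochner formula gives $\Delta|W|^2\ge|\nabla W|^2$. Together with $|\partial|W|^2|\le|\nabla W||W|$, this gives $\Delta\log(|W|^2+\varepsilon)\ge0$. Let $\varepsilon\to0$.
\end{proof}

It is convenient to replace \eqref{eqn:D} by a heat kernel average. Fix a smooth function $\eta\ge0$ with compact support in $B_1$ and $\int\eta\,dV=1$.

\begin{defn}
For a positive Radon measure $\mu$, let
$$N(\mu,t)=\int_0^t\!\int_MP_s\eta\,d\mu\,ds,\qquad\deg\mu=\limsup_{t\to\infty}\frac{N(\mu,t)}{\log t}.$$
For a closed positive $(1,1)$-current $T$, let $\deg T=\deg(\tr T)$.
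\end{defn}

The following comparison is proved in the Appendix.

\begin{lemma}\label{lem:compare}
We have $c(n)D(\mu)\le\deg\mu\le C(n)D(\mu)$. If these quantities are finite, then $\mu(B_r)$ grows at most polynomially, and $\int\sup_{s\le t}|P_s\xi|\,d\mu<\infty$ for every $t>0$ and every bounded function $\xi$ with compact support.
\end{lemma}

For $\lambda>0$ put $G_\lambda=\int_0^\infty e^{-\lambda s}P_s\eta\,ds$. This function is smooth and positive, and tends to $0$ at infinity by \eqref{eqn:gauss}. It satisfies
$$\Delta G_\lambda=\lambda G_\lambda-\eta,\qquad\lambda G_\lambda\le\sup\eta,\qquad\int\lambda G_\lambda\,dV=1.$$
Also $|\nabla G_\lambda|\le C_\lambda G_\lambda$ on $M$. Indeed, outside a compact set this is the gradient estimate of Cheng--Yau (\cite{CY}) for the harmonic function $G_\lambda(x)\cos(\sqrt{2\lambda}\,y)$ near $y=0$. By Fubini's theorem, for every $\varepsilon>0$,
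$$\int G_\lambda\,d\mu=\int_0^\infty\lambda e^{-\lambda t}N(\mu,t)\,dt\ge e^{-\varepsilon}N(\mu,\varepsilon/\lambda).$$
The equality and the inequality together give
\begin{equation}\label{eqn:abel}
\deg\mu=\limsup_{\lambda\to0}\frac{1}{\log(1/\lambda)}\int G_\lambda\,d\mu.
\end{equation}

\begin{lemma}\label{lem:jensen}
Let $u\in L^1_{loc}(M)$ satisfy $\Delta u\ge\mu-\nu$, where $\mu,\nu$ are positive Radon measures. If $\int G_\lambda\,d\nu$ and $\int u^+G_\lambda\,dV$ are finite, then
$$\int u\eta\,dV+\int G_\lambda\,d\mu\le\int G_\lambda\,d\nu+\lambda\int uG_\lambda\,dV.$$
\end{lemma}
\begin{proof}
Write $G=G_\lambda$. Choose a smooth convex function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi'=1$ on $[2,\infty)$. The functions $\zeta_\varepsilon=\varepsilon\chi(G/\varepsilon)$ are smooth and compactly supported, and increase to $G$ as $\varepsilon\downarrow0$. We have
$$\Delta\zeta_\varepsilon=\chi'(G/\varepsilon)(\lambda G-\eta)+\varepsilon^{-1}\chi''(G/\varepsilon)|\partial G|^2.$$
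The last term is nonnegative, is supported in $\{G\le2\varepsilon\}$, and is at most $C_\lambda G$. For small $\varepsilon$ we have $\chi'(G/\varepsilon)=1$ on the support of $\eta$. Hence
$$\int\zeta_\varepsilon\,d\mu-\int\zeta_\varepsilon\,d\nu\le\lambda\int u\,\chi'(G/\varepsilon)G\,dV-\int u\eta\,dV+C_\lambda\int_{\{G\le2\varepsilon\}}u^+G\,dV.$$
The last integral tends to $0$. The other terms converge by monotone convergence, applied separately to $u^+$ and $u^-$.
\end{proof}

\begin{prop}\label{prop:key}
Let $u\in L^1_{loc}(M)$ satisfy $\Delta u\ge\mu-\nu$, where $\mu,\nu\ge0$ and $\deg\nu<\infty$.
\begin{enumerate}[label=(\roman*)]
\item If $e^u$ is bounded or integrable, then $\deg\mu\le\deg\nu$.
\item If $e^u\le Ce_1\cdots e_j$ almost everywhere, where the $e_i\ge0$ are functions of finite degree, then
$$\deg\mu+j\le\deg\nu.$$
\end{enumerate}
\end{prop}
\begin{proof}
In all cases $u^+G_\lambda$ is integrable, so Lemma \ref{lem:jensen} applies. We use the concavity of the logarithm and the probability measure $\lambda G_\lambda dV$. In case (i),
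$$\lambda\int uG_\lambda\,dV\le\log\int e^u\lambda G_\lambda\,dV\le C.$$
In case (ii), by \eqref{eqn:abel}, for small $\lambda$ we have
$$\lambda\int uG_\lambda\,dV\le C+\sum_{i=1}^j\log\Big(\lambda\int e_iG_\lambda\,dV\Big)\le C-j\log\frac1\lambda+j\log\log\frac1\lambda.$$
Insert these bounds in Lemma \ref{lem:jensen}, divide by $\log(1/\lambda)$, and use \eqref{eqn:abel}.
\end{proof}

\section{Identifying the function field}

Let $U\ne0$ be a finite dimensional space of meromorphic functions on $M$. After removing the common divisor of its elements, we can view $U$ as a space of holomorphic sections of a line bundle $L_U$, with base locus of codimension at least $2$. Choose an inner product on $U$ and an orthonormal basis $\{s_i\}$, and put
$$\varphi_U=\log\sum|s_i|^2,\qquad T_U=\ddbar\varphi_U,\qquad\deg U=\deg T_U.$$
A closed positive $(1,1)$-current has no mass on an analytic set of codimension at least $2$. Hence $\tr T_U$ is a locally integrable function $e_U$, the energy density of the meromorphic map defined by $U$. Multiplying $U$ by a nonzero meromorphic function does not change $T_U$.

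\begin{lemma}\label{lem:fmt}
Let $(L,e^{-\varphi})$ have curvature $T\ge0$. Let $s_0,\dots,s_m$ be linearly independent holomorphic sections such that $\sum|s_i|^2e^{-\varphi}$ is bounded or integrable. Then the span $U$ of the $s_i/s_0$ satisfies $\deg U\le\deg T$.
\end{lemma}
\begin{proof}
We may assume that $\deg T<\infty$ and, after a linear change, that the $s_i$ are orthonormal. The function $u=\log\sum|s_i|^2-\varphi$ satisfies $\ddbar u\ge T_U-T$, since the common divisor of the $s_i$ is effective. Apply Proposition \ref{prop:key}(i).
\end{proof}

It follows that $\deg U$ does not depend on the inner product, and that
\begin{equation}\label{eqn:subadd}
\deg U'\le\deg U\quad\text{if }U'\subset U,\qquad\deg(U_1U_2)\le\deg U_1+\deg U_2,
\end{equation}
where $U_1U_2$ is the span of the products. By Lemma \ref{lem:compare}, $f\in\cK(M)$ if and only if $\langle1,f\rangle$ has finite degree. The space $\langle1,f\rangle\langle1,g\rangle$ contains $1$, $f+g$ and $fg$, and $\langle1,1/f\rangle=f^{-1}\langle1,f\rangle$. Thus $\cK(M)$ is a field, and each of its nonzero finite dimensional subspaces has finite degree.

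For $x\in M$, let $E_k(x)\subset U$ be the space of sections vanishing to order at least $k$ at $x$. Let $r_k$ be the dimension of $E_k(x)/E_{k+1}(x)$ for general $x$, so that $\sum r_k=\dim U$.

\begin{prop}\label{prop:wronskian}
If $\deg U<\infty$, then
$$\sum_kk\,r_k\le\dim U\cdot\deg U.$$
\end{prop}
\begin{proof}
Write $L=L_U$. Let $\mathcal E_0=U\otimes\cO_M$, and for $k\ge1$ let $\mathcal E_k$ be the kernel of the jet map $U\otimes\cO_M\to J^{k-1}(L)$. These are coherent sheaves with torsion free quotients $\mathcal E_0/\mathcal E_k$. Let $m$ be the last index with $\mathcal E_m\ne0$. The $k$-th derivative defines an injection
$$\beta_k:\mathcal E_k/\mathcal E_{k+1}\to\Omega^{\otimes k}\otimes L.$$
Let $M^\circ$ be the set on which the jet maps of order at most $m$ all have maximal rank. Its complement is a proper analytic subset. On $M^\circ$ the sheaf $\mathcal E_k$ is the subbundle $E_k$ with fibers $E_k(x)$. We give these bundles and their quotients the metrics induced from $U$, and we give $L$ the metric $e^{-\varphi_U}$. Then $\beta_0$ is an isometry on $M^\circ$.

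Let $D_k=\det\mathcal E_k$, a line bundle on $M$. It maps to a trivial bundle $\Lambda^{\operatorname{rk}\mathcal E_k}U\otimes\cO_M$, with zeros in codimension at least $2$. The induced singular metric on $D_k$ has curvature $-T_k$, where $T_k\ge0$ and $e_k=\tr T_k$ is a locally integrable function. We have
$$e_0=e_{m+1}=0,\qquad e_1=e_U.$$
On $M^\circ$ the curvature formula for subbundles gives $e_k=|A_k|^2$, where $A_k:E_k\to\Omega\otimes(U/E_k)$ is the second fundamental form.

We claim that on $M^\circ$
\begin{equation}\label{eqn:beta}
|\beta_k|^2\le Ce_1\cdots e_k.
\end{equation}
In local coordinates and a frame of $L$, a holomorphic section of $E_k$ is a function $\sigma(x,y)$ with $\sigma(x,\cdot)\in U$ and $\partial_y^a\sigma(x,x)=0$ for $|a|\le k-1$. Differentiating this identity gives
$$\partial_y^a\partial_{x_i}\sigma(x,x)=-\partial_y^a\partial_{y_i}\sigma(x,x),\qquad|a|\le k-1.$$
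Hence $\partial_{x_i}\sigma$ is a section of $E_{k-1}$, and $\beta_k(\sigma)=-(1\otimes\beta_{k-1})(A_k\sigma)$. So $|\beta_k|\le C|A_k||\beta_{k-1}|$, and \eqref{eqn:beta} follows by induction.

Outside an analytic set of codimension at least $2$, all the sheaves $\mathcal E_k$ and $\mathcal E_k/\mathcal E_{k+1}$ are locally free. There $W_k=\Lambda^{r_k}\beta_k$ is a nonzero holomorphic section of
$$\Omega^{\otimes kr_k}\otimes L^{r_k}\otimes D_k^{-1}\otimes D_{k+1}.$$
It extends to $M$ by Hartogs' theorem. Let $u_k$ be the logarithm of its squared norm. By Lemma \ref{lem:bochner} and \eqref{eqn:beta},
\begin{equation}\label{eqn:uk}
\Delta u_k\ge e_{k+1}-e_k-r_ke_1,\qquad e^{u_k}\le C(e_1\cdots e_k)^{r_k}.
\end{equation}
If $e_1,\dots,e_k$ have finite degree, then so does $e_{k+1}$, by \eqref{eqn:uk} and Proposition \ref{prop:key}(ii). Thus every $e_k$ has finite degree.

Finally, $u=u_0+\dots+u_m$ satisfies $\Delta u\ge-(\dim U)e_1$, because the sum telescopes. Moreover $e^u$ is bounded by a constant times a product of $\sum kr_k$ functions of finite degree. Proposition \ref{prop:key}(ii) with $\mu=0$ finishes the proof.
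\end{proof}

\begin{corr}\label{cor:dim}
If the meromorphic map defined by $U$ has generic rank $q$, and $\deg U<\infty$, then
$$\dim U\le2(2\deg U+1)^q.$$
\end{corr}
\begin{proof}
By Proposition \ref{prop:wronskian}, $\sum_{k\le2\deg U}r_k\ge\frac12\dim U$. Near a general point, the ratios of elements of $U$ are functions of $q$ local coordinates. Hence $r_0+\dots+r_k\le\binom{k+q}{q}\le(k+1)^q$ for every $k$.
\end{proof}

\begin{prop}\label{prop:field}
Let $\kappa$ be the largest integer for which there are $f_1,\dots,f_\kappa\in\cK(M)$ with $df_1\wedge\dots\wedge df_\kappa\not\equiv0$. Then $\cK(M)$ is a finite extension of $\mathbb C(f_1,\dots,f_\kappa)$. In particular $\kappa(M)=\kappa\le n$.
\end{prop}
\begin{proof}
If $\kappa=0$, then $\cK(M)=\mathbb C$. Otherwise put $U=\langle1,f_1,\dots,f_\kappa\rangle$, and note that the $f_i$ are algebraically independent. Let $g_1,\dots,g_l\in\cK(M)$ be linearly independent over $\mathbb C(f_1,\dots,f_\kappa)$, and let $U'$ be their span over $\mathbb C$. The space $U^kU'$ has dimension $l\binom{k+\kappa}{\kappa}$, and it defines a map of rank at most $\kappa$. By \eqref{eqn:subadd} and Corollary \ref{cor:dim},
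$$l\binom{k+\kappa}{\kappa}\le2\big(2k\deg U+2\deg U'+1\big)^\kappa.$$
Letting $k\to\infty$, we get $l\le2\,\kappa!\,(2\deg U)^\kappa$.
\end{proof}

\begin{prop}\label{prop:RC}
Every projective manifold $Y$ with $\mathbb C(Y)\cong\cK(M)$ is rationally connected.
\end{prop}
\begin{proof}
We may assume $\kappa(M)>0$. Embed $Y$ in a projective space with coordinates $X_i$, so that it lies in no hyperplane. Let $U\subset\cK(M)$ be the span of the $X_i/X_0$. Outside its base locus, $U$ defines a holomorphic map $F$ to $Y$ with $F^*\cO(1)=L_U$. Since $U$ generates $\cK(M)$, Proposition \ref{prop:field} shows that $dF$ is surjective at a general point.

Let $0\ne\sigma\in H^0(Y,\Omega_Y^{\otimes j}\otimes\cO(l))$. Then $F^*\sigma\ne0$, and it extends to a holomorphic section of $\Omega^{\otimes j}\otimes L_U^l$ on $M$. The norm of $\sigma$ in the Fubini--Study metrics is bounded. Hence $u=\log|F^*\sigma|^2-l\varphi_U$ satisfies $e^u\le Ce_U^j$. By Lemma \ref{lem:bochner}, $\Delta u\ge-le_U$. Proposition \ref{prop:key}(ii) gives $j\le l\deg U$, so Theorem \ref{thm:CDP} applies.
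\end{proof}

\section{Estimates at large scales}

In this section we count sections of high powers of a semipositive line bundle. No pointwise upper bound on its curvature is assumed.

\begin{prop}\label{prop:count}
Let $(L,e^{-\varphi})$ be a holomorphic line bundle with a possibly singular metric, whose curvature $T\ge0$ has finite degree. Let $U_k\subset H^0(M,L^k)$ be finite dimensional subspaces. Suppose that there are a smooth metric $e^{-\varphi'}$ on $L$ and constants $A,\rho_0>0$ such that
\begin{equation}\label{eqn:hyp}
\int_{B_R}|s|^2e^{-k\varphi}dV\le e^{Ak}V(R)\int_{B_{\rho_0}}|s|^2e^{-k\varphi'}dV
\end{equation}
for all $k\ge1$, $R\ge\rho_0$ and $s\in U_k$. Then
$$\limsup_{k\to\infty}\frac{\dim U_k}{k^n}\le C(n)\,\theta(M)\,(\deg T)^n.$$
\end{prop}
\begin{proof}
In this proof $C$ and $C_1$ depend only on $n$. Fix $d>\deg T$. We may assume $U_k\ne0$.

\medskip
\noindent\emph{Step 1: smoothing the metric.} Let $\mu=\tr T$ and $w_t=\int_0^tP_s\mu\,ds\ge0$. By Lemma \ref{lem:compare} and Fubini's theorem, $w_t$ is locally integrable, and for $\xi\in C_c^\infty(M)$,
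$$\int w_t\,\Delta\xi\,dV=\int_0^t\!\int P_s(\Delta\xi)\,d\mu\,ds=\int(P_t\xi-\xi)\,d\mu.$$
Thus $\Delta(\varphi+w_t)=P_t\mu$, which is smooth for $t>0$. By elliptic regularity, $\varphi+w_t$ agrees almost everywhere with the weight of a smooth metric on $L$.

For $j\ge0$ put $R_j=2^j$ and $t_j=4^j$. Let $\psi_j$ be the smooth weight $\varphi+w_{t_j}$, and let
$$a_j=N(\mu,t_{j+2})-N(\mu,t_{j+1})\ge0.$$
Apply \eqref{eqn:harnack} with $x\in B_{2R_j}$, $s\in[t_j,4t_j]$, $y\in B_1$ and $s'\in[8t_j,16t_j]$. Integrating against $\eta(y)\,dV(y)\,ds'$ gives $t_jP_s\mu(x)\le Ca_j$. Therefore
\begin{equation}\label{eqn:psi}
\Delta\psi_j\le Ca_jR_j^{-2},\qquad0\le\psi_{j+1}-\psi_j\le Ca_j\qquad\text{on }B_{2R_j}.
\end{equation}

\medskip
\noindent\emph{Step 2: choosing a scale.} Consider the positive definite hermitian forms on $U_k$
$$Q_j(s)=\int_{B_{R_j}}|s|^2e^{-k\psi_j}dV,\qquad Q_j'(s)=\int_{B_{2R_j}}|s|^2e^{-k\psi_j}dV.$$
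By \eqref{eqn:psi}, $Q_j\le Q_j'\le e^{Cka_j}Q_{j+1}$. Put
$$b_j=\frac1{k\dim U_k}\log\frac{\det Q_j'}{\det Q_j}\ge0.$$
Fix $j_0$ with $R_{j_0}\ge\rho_0$, and let $J>j_0$. We have $\psi_{2J}\ge\varphi$ almost everywhere, and $\psi_{j_0}-\varphi'$ is bounded on $B_{\rho_0}$. So \eqref{eqn:hyp} gives $Q_{2J}\le e^{A'k}V(R_{2J})Q_{j_0}$, with $A'$ independent of $J$ and $k$. The determinants telescope, and we obtain
$$\sum_{j=j_0}^{2J-1}(a_j+b_j)\le C\,N(\mu,t_{2J+1})+A'+\frac{\log V(R_{2J})}{k}.$$
If $J$ is large, and $k$ is large in terms of $J$, the right side is at most $C_1dJ$. Hence there is an index $j\in[J,2J)$, depending on $k$, with
\begin{equation}\label{eqn:good}
a_j+b_j\le C_1d.
\end{equation}
The eigenvalues of $Q_j'$ with respect to $Q_j$ are at least $1$, and the mean of their logarithms is $kb_j$. So there is a subspace $U'\subset U_k$ with
\begin{equation}\label{eqn:half}
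\dim U'\ge\tfrac12\dim U_k,\qquad Q_j'\le e^{2C_1kd}Q_j\quad\text{on }U'.
\end{equation}

\medskip
\noindent\emph{Step 3: counting at this scale.} Write $R=R_j$, $b=2C_1d$ and $\psi=\psi_j+br^2/R^2$. For $s\in U'$, \eqref{eqn:half} gives
$$\int_{B_{2R}\setminus B_{3R/2}}|s|^2e^{-k\psi}dV\le e^{-9kb/4}Q_j'(s)\le e^{-5kb/4}Q_j(s)\le\int_{B_R}|s|^2e^{-k\psi}dV.$$
Let $\{s_i\}$ be a basis of $U'$ that is orthonormal for $\|s\|^2=\int_{B_{2R}}|s|^2e^{-k\psi}dV$. Each $s_i$ has at least half of its mass in $B_{3R/2}$, so
\begin{equation}\label{eqn:trace}
\dim U'\le2\int_{B_{3R/2}}\sum_i|s_i|^2e^{-k\psi}dV.
\end{equation}

By \eqref{eqn:psi}, \eqref{eqn:good} and the Laplacian comparison $\Delta r^2\le2n$, we have $\Delta\psi\le CdR^{-2}$ weakly on $B_{2R}$. Thus $f=|s|^2e^{-k\psi}$ satisfies $\Delta f\ge-CkdR^{-2}f$ there. Let $\rho=R/\sqrt{kd}$. With $J$ fixed, all the balls involved lie in a fixed compact set, and $\rho\to0$ as $k\to\infty$. So for large $k$ we have $\rho\le R/2$ and $\Vol B(x,\rho)\ge c(n)\rho^{2n}$ for all $x\in B_{3R/2}$. By \eqref{eqn:mv}, at such $x$,
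$$\sum_i|s_i|^2e^{-k\psi}(x)=\sup_{s\in U',\,\|s\|=1}|s|^2e^{-k\psi}(x)\le C\frac{(kd)^n}{R^{2n}}.$$
Combining this with \eqref{eqn:half}, \eqref{eqn:trace} and the Bishop--Gromov inequality, we find
$$\frac{\dim U_k}{k^n}\le Cd^n\,\frac{V(2R)}{R^{2n}}\le Cd^n\,\frac{V(R_J)}{R_J^{2n}}.$$
Now let $k\to\infty$, then $J\to\infty$, and finally $d\to\deg T$.
\end{proof}

For smooth metrics, suitable spaces $U_k$ come from the standard peak section construction. Let $\cH_k$ be the Hilbert space of holomorphic sections of $L^k$ with $\|s\|^2=\int_M|s|^2e^{-k\varphi}dV<\infty$. Let $\mathcal B_k=\sup_{\|s\|\le1}|s|^2e^{-k\varphi}$ be its Bergman function.

\begin{lemma}\label{lem:peak}
Suppose that $\varphi$ is smooth, that $T=\ddbar\varphi\ge0$ on $M$, and that $T>0$ at $x$. Then
$$\liminf_{k\to\infty}k^{-n}\mathcal B_k(x)\ge(2\pi)^{-n}\frac{T^n}{\omega^n}(x).$$
For large $k$ there are $s_0,\dots,s_n\in\cH_k$ such that $s_1/s_0,\dots,s_n/s_0$ are local coordinates at $x$.
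\end{lemma}
\begin{proof}
Choose coordinates $z$ centered at $x$ and a frame $\mathbf e$ of $L$ in which $\varphi=|z|^2+O(|z|^3)$. Let $\chi$ be a cut-off function, equal to $1$ near $x$, and supported in a small ball where $\varphi\ge|z|^2/2$ and $T>0$. Put $\sigma_0=\chi\mathbf e^k$ and $\sigma_i=\chi z_i\mathbf e^k$. Then $\|\bar\partial\sigma_i\|^2\le Ce^{-ck}$.

We regard $\sigma_i$ as an $(n,0)$-form with values in $L^k\otimes K_M^{-1}$, whose curvature is $kT+\ric\ge kT$. Theorem \ref{thm:L2} gives $v_i$ with $s_i=\sigma_i-v_i\in\cH_k$ and $\|v_i\|^2\le Ce^{-ck}$. For large $k$, on the ball $|z|\le k^{-1/2}$ the section $v_i$ is holomorphic and $k\varphi$ is uniformly bounded. By Cauchy's estimates, the $1$-jet of $v_i$ at $x$ tends to $0$. This proves the second statement. The first follows because
$$\|\sigma_0\|^2=(1+o(1))\Big(\frac{2\pi}{k}\Big)^n\frac{\omega^n}{T^n}(x).\qedhere$$
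\end{proof}

\begin{prop}\label{prop:chern}
Let $(L,e^{-\varphi})$ be a holomorphic line bundle with a smooth metric, whose curvature $T\ge0$ has finite degree. Then
$$\int_MT^n\le C(n)\,\theta(M)\,(\deg T)^n.$$
\end{prop}
\begin{proof}
Fix $\rho_0>1$. By Montel's theorem, the form $q(s)=\int_{B_{\rho_0}}|s|^2e^{-k\varphi}dV$ is given by a compact operator on $\cH_k$. Let $U_k$ be the span of its eigenvectors with eigenvalue at least $e^{-k}$. This space is finite dimensional, and $\|s\|^2\le e^kq(s)$ on it. So \eqref{eqn:hyp} holds with $\varphi'=\varphi$ and a suitable $A$.

If $s\perp U_k$, then $q(s)\le e^{-k}\|s\|^2$. Applying \eqref{eqn:mv} on balls of radius $k^{-1/2}$, we get
$$|s|^2e^{-k\varphi}\le Ck^ne^{-k}\|s\|^2\quad\text{on }B_{\rho_0-1},$$
with $C$ independent of $k$. The function $\mathcal B_k$ is the sum of the Bergman functions of $U_k$ and $U_k^\perp$, and the first of these has integral $\dim U_k$. Hence
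$$\dim U_k\ge\int_{B_{\rho_0-1}}\mathcal B_k\,dV-o(1).$$
By Lemma \ref{lem:peak} and Fatou's lemma,
$$\liminf_{k\to\infty}\frac{\dim U_k}{k^n}\ge c(n)\int_{B_{\rho_0-1}}T^n.$$
Apply Proposition \ref{prop:count} and let $\rho_0\to\infty$.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Part (1) is Proposition \ref{prop:field}. By resolution of singularities, $\cK(M)$ has a smooth projective model, so (2) follows from Proposition \ref{prop:RC}.

Suppose $\kappa(M)=n$. By Proposition \ref{prop:field} there are $f_1,\dots,f_n\in\cK(M)$ with $df_1\wedge\dots\wedge df_n\not\equiv0$. Put $U=\langle1,f_1,\dots,f_n\rangle$, and let $s_0,\dots,s_n$ be the corresponding sections of $L_U$, which we declare to be orthonormal. Let $U_k$ consist of the sections $s=P(s_0,\dots,s_n)$, where $P$ is a homogeneous polynomial of degree $k$. Then $\dim U_k=\binom{k+n}{n}$.

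We check \eqref{eqn:hyp} for $\varphi=\varphi_U$. Near a general point $s_0\ne0$ and $f=(f_1,\dots,f_n)$ is a local biholomorphism. Choose a relatively compact open subset $O$ of this neighborhood that $f$ maps onto a polydisc $\Pi$. Monomials centered at the center of $\Pi$ are orthogonal in $L^2(\Pi)$, and those of degree at most $k$ have norm at least $e^{-Ck}$. Hence the coefficients of $P$ are bounded by $e^{Ck}\|P(1,\cdot)\|_{L^2(\Pi)}$. For any smooth metric $e^{-\varphi'}$ on $L_U$, it follows that
$$|s|^2e^{-k\varphi_U}\le\sup_{|X|=1}|P(X)|^2\le e^{Ak}\int_O|s|^2e^{-k\varphi'}dV$$
outside the base locus, with $A$ independent of $k$ and $P$. This gives \eqref{eqn:hyp} as soon as $O\subset B_{\rho_0}$. By Proposition \ref{prop:count},
$$\frac1{n!}\le C(n)\,\theta(M)\,(\deg U)^n.$$
Therefore $\theta(M)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Let $f$ be holomorphic with $|f|\le C(1+r)^d$, and put $u=\log(1+|f|^2)\ge0$. By \eqref{eqn:gauss}, $\int(1+r^2)P_s\eta\,dV\le C(1+s)$. Hence for $\lambda\le1$,
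$$\lambda\int uG_\lambda\,dV\le C+d\log\int(1+r^2)\lambda G_\lambda\,dV\le C+d\log\frac1\lambda.$$
Lemma \ref{lem:jensen} with $\mu=\Delta u$ and $\nu=0$, together with \eqref{eqn:abel}, gives $\deg\langle1,f\rangle\le d$. So $f\in\cK(M)$. The hypothesis therefore implies $\kappa(M)=n$, and Theorem \ref{thm:1}(3) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The metric induced by $\omega$ on $L=K_M^{-1}$ has curvature $\ric$, whose trace is $S$. So \eqref{eqn:ricn} follows from Proposition \ref{prop:chern} and Lemma \ref{lem:compare}.

Now suppose that $\ric>0$ at some point $x$. If (a) holds, then $V(r)\ge\theta(M)r^{2n}$ for all $r$. Theorem \ref{thm:JL}, applied to $r^{-2}\omega$, gives $\int_{B_r}S\,dV\le Cr^{2n-2}$, and (b) follows. Clearly (b) implies (c).

Assume (c). Lemma \ref{lem:peak} gives square integrable sections $s_0,\dots,s_n$ of some $K_M^{-k}$ whose ratios $s_i/s_0$ are local coordinates at $x$. By Lemma \ref{lem:fmt}, their span has degree at most $k\deg\ric<\infty$. These ratios thus lie in $\cK(M)$, which proves (d). Finally, (d) implies (a) by Theorem \ref{thm:1}(3).
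\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
By Theorem \ref{thm:2}, $M$ has maximal volume growth. By \cite[Theorem 1.5]{DL}, a complete noncompact K\"ahler manifold with $\ric>0$ and maximal volume growth is biholomorphic to a quasi-projective variety.
\end{proof}

\section*{Appendix}

Here we prove Lemma \ref{lem:compare}. Put $m(r)=\mu(B_r)/V(r)$ and $I(R)=\int_1^Rr\,m(r)\,dr$, so that $D(\mu)=\limsup I(R)/\log R$. For $s\ge1$, \eqref{eqn:gauss} and volume doubling give
$$\frac{c\,\mathbf 1_{B_{\sqrt s}}}{V(\sqrt s)}\le P_s\eta\le\frac{C\,e^{-cr^2/s}}{V(\sqrt s)},$$
with constants depending only on $n$. Decomposing $M$ into dyadic annuli, we obtain
$$c\,m(\sqrt s)\le\int P_s\eta\,d\mu\le C\sum_{j\ge0}4^{nj}e^{-c4^j}m(2^j\sqrt s).$$
Integration over $s\in[1,t]$ yields
$$c\,I(\sqrt t)\le\int_1^t\!\int P_s\eta\,d\mu\,ds\le C\sum_{j\ge0}4^{nj}e^{-c4^j}I(2^j\sqrt t).$$
The left inequality gives $c(n)D(\mu)\le\deg\mu$.

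Suppose now that $D(\mu)<\infty$. For $r\ge1$ we have $r^2\mu(B_r)\le V(2r)I(2r)$, so $\mu(B_r)$ grows at most polynomially. Let $\xi$ be bounded with compact support. By \eqref{eqn:gauss} and the bound $|P_s\xi|\le\sup|\xi|$, we have $\sup_{s\le t}|P_s\xi|\le C'e^{-c'r^2}$, where $C'$ and $c'$ depend on $M$, $\xi$ and $t$. This function is $\mu$-integrable. In particular $N(\mu,1)<\infty$.

Finally, for any $D'>D(\mu)$ there is $C''$ with $I(R)\le D'\log R+C''$ for all $R\ge1$. The right inequality above then gives $N(\mu,t)\le C(n)D'\log t+O(1)$. Hence $\deg\mu\le C(n)D(\mu)$.

\end{document}
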